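# The greatest common divisor of two trinomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1976 Weinberger asked whether the number of terms of the greatest common divisor of two polynomials is bounded in terms of their numbers of terms. Schinzel answered this in every case except that of two trinomials in characteristic zero. We settle that case: two essentially different complex trinomials whose exponent gaps have no common factor have at most $C$ common nonzero roots, where $C$ is an absolute constant. We deduce absolute bounds for multiple roots of quadrinomials and for multisecant lines of monomial curves.

## 1. Introduction

For a field $K$, let $A(k,l,K)$ be the supremum of the number of terms of $\gcd(f,g)$, where $f,g\in K[x]$ have exactly $k$ and $l$ terms. Weinberger's problem (see [S1]) asks when it is finite.

### Previous results

Schinzel [S1] determined $A(k,l,K)$ for $2\le k\le l$ whenever $(k,l,\operatorname{char}K)\ne(3,3,0)$. It equals $2$ for $k=l=2$, it equals $3$ for $(k,l)=(2,3)$ in characteristic zero, and it is infinite otherwise.

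He studied the remaining case in [S2]. The bounds obtained there either grow with the exponents or hold outside exceptional sets that depend on the exponents. To our knowledge, finiteness has remained open even for $K=\mathbb Q$. The identity (cf. [S2])
$$\gcd(x^7+9x^2+27,\ x^{15}-27x^9+729)=x^5+3x^4+6x^3+9x^2+9x+9$$
shows that $A(3,3,\mathbb Q)\ge6$. Schlickewei and Viola [SV] treated the dual question of how many trinomials a given polynomial can divide.

The main general result on common roots of sparse polynomials is the theorem of Bombieri and Zannier ([S3, Appendix], [BMZ]). It was applied to greatest common divisors in [FGS], refined in [ASZ], and made explicit in [AAS]. These results depend on, or restrict, the height of the coefficients. Weinberger's problem requires a bound independent of both the exponents and the coefficients.

### New results

Up to a factor $cx^j$, every trinomial can be written uniquely as
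$$\alpha x^{-p}+\beta x^{q}-1,\qquad \alpha\beta\neq0,\quad p,q\ge1 .$$
We call $(p,q)$ its *gaps* and $p+q$ its *degree*. Two trinomials are *associate* if they differ by a factor $cx^j$. Roots are always nonzero and are counted without multiplicity.

**Theorem 1.1.** *There is an absolute constant $C$ such that any two non-associate complex trinomials, with gaps $(p,q)$ and $(r,s)$ satisfying $\gcd(p,q,r,s)=1$, have at most $C$ common roots.*

**Corollary 1.2.** *For every field $K$ of characteristic zero, $A(3,3,K)\le 2C+1$.*

Together with [S1], this decides every case of Weinberger's question. Our proof gives no numerical value for $C$. The example above shows that $C\ge5$.

**Corollary 1.3.**

1. *A complex quadrinomial whose exponent differences have greatest common divisor $1$ has at most $C$ multiple roots.*
2. *Let $n\ge3$ and let $a_0<\dots<a_n$ be integers. A line in $\mathbb P^n$ contains at most $C$ points $(x^{a_0}:\dots:x^{a_n})$ with $x\in\mathbb C^\times$, unless it is the closure of a coset of a one-dimensional subtorus.*

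For any number of terms we obtain a weaker bound, still uniform in the coefficients. For $V\subset\mathbb G_m^n$, let $V^\circ$ be the complement in $V$ of all positive-dimensional cosets of subtori contained in $V$. Write $x^a=(x^{a_1},\dots,x^{a_n})$, and let $\|\cdot\|$ be the sup norm.

**Theorem 1.4.** *Given $n\ge2$, $D\geq 1$ and $\varepsilon>0$, there is $B$ with the following property. Let $V\subset\mathbb G_m^n$ be defined by two coprime complex polynomials of degree at most $D$. Let $a\in\mathbb Z^n$ be primitive and not orthogonal to any nonzero integer vector of norm at most $B$. Then $x^a\in V^\circ$ for at most $\|a\|^\varepsilon$ values $x\in\mathbb C^\times$.*

### Method

One step resembles the work of Bogart and Katz [BK] on lifting tropical curves. They obtain local obstructions by passing to initial degenerations, and they constrain special points of a fewnomial using only its support. In particular, they solve a linear system for the coefficients and thereby restrict the ratio of two singular points [BK, §8].

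We use a similar system for common roots, at every place of a number field. Two trinomials may have the same tropicalization, consisting of two points. We show that, after a normalization and away from primes dividing the gaps, three common roots with non-torsion ratios cannot be spread over both points. Hence ratios of common roots have height $O(\log N)$, where $N$ is the larger degree (§5).

Two more steps complete the proof. If there are many common roots, then many of their ratios have degree $N^{o(1)}$ over $\mathbb Q$ (§§3–4). This follows the Pila–Zannier strategy [PZ], as developed by Habegger and Pila [HP]. As in [CHM], we use several points at once to outweigh the unknown coefficients. Finally, linear forms in logarithms show that a trinomial cannot have many roots whose ratios are independent and have both small height and small degree (§6).

**Notation.** We write $h$ for the absolute logarithmic Weil height. Absolute values on $\overline{\mathbb Q}$ extend the usual or an $\ell$-adic absolute value on $\mathbb Q$. If $\theta\ne0$ lies in a number field of degree $d$, Liouville's inequality gives
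$$\log|\theta|\ge-d\,h(\theta).\tag{1}$$
If $\theta$ is not a root of unity, a weak form of Dobrowolski's theorem [Do] gives
$$h(\theta)\gg d^{-2}.\tag{2}$$
Implied constants are absolute.

## 2. Elementary reductions

For a trinomial with gaps $(p,q)$, put $u(x)=\alpha x^{-p}$ and $v(x)=\beta x^q$. Its roots are the solutions of $u(x)+v(x)=1$.

Let $z,x$ be roots and put $t=z/x$. Then $u(z)+t^qv(x)=1$ and $t^pu(z)+v(x)=1$. If $t^{p+q}\ne1$, solving this system gives
$$u(x)=\frac{t^p(1-t^q)}{1-t^{p+q}},\qquad v(x)=\frac{1-t^p}{1-t^{p+q}}.\tag{3}$$
The substitution $x\mapsto1/x$, which we call *inversion*, exchanges the two gaps.

**Lemma 2.1.** *Two trinomials with $\gcd(p,q,r,s)=1$ have at most four common roots of any given complex modulus.*

*Proof.* The modulus fixes $|u|$ and $|1-u|$, which leaves at most two values of $(u,v)$. The same holds for the second trinomial. So there are at most four values of $(x^p,x^q,x^r,x^s)$, and each determines $x$. ∎

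Call a pair of trinomials *reduced* if its coefficients are algebraic, $\gcd(p,q,r,s)=1$, $p\ne r$ and $q\ne s$.

**Lemma 2.2.** *It suffices to prove Theorem 1.1 for reduced pairs.*

*Proof.* Write the second trinomial as $\alpha'x^{-r}+\beta'x^s-1$. If $(p,q)=(r,s)$, then $(x^{-p},x^q)$ lies on two distinct lines, so there is at most one common root.

Suppose exactly one of $p=r$, $q=s$ holds. By inversion and symmetry, assume $p=r$ and $q<s$. Every common root satisfies
$$(\alpha-\alpha')x^{-p}+\beta x^q-\beta'x^s=0.$$
If $\alpha=\alpha'$, this fixes $|x|$, and Lemma 2.1 applies. Otherwise the left side is a trinomial with gaps $(p+q,s-q)$, which we use in place of the first trinomial. Both gaps now differ from the corresponding gaps $(p,s)$, and the greatest common divisor is still $1$.

Finally, for fixed gaps, the existence of nonzero coefficients and $k$ distinct common roots is expressed by polynomial equations and inequations over $\mathbb Q$. If these have a complex solution, they have an algebraic one. ∎

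## 3. A transcendence inequality

Fix integers $N_\nu\to\infty$ and a nonprincipal ultrafilter on the indices $\nu\in\mathbb N$. "Almost all" refers to this ultrafilter, and ${}^*X$ denotes the ultrapower of $X$. An element $[m_\nu]\in{}^*\mathbb Z$ is *moderate* if there is a fixed $k$ with $|m_\nu|\le N_\nu^k$ for almost all $\nu$. Put $F={}^*\overline{\mathbb Q}\subset{}^*\mathbb C$ and
$$F_0=\bigl\{[x_\nu]\in F:\ \text{for every }\delta>0,\ [\mathbb Q(x_\nu):\mathbb Q]\le N_\nu^\delta\text{ for almost all }\nu\bigr\}.$$
Degrees are submultiplicative, so $F_0$ is an algebraically closed subfield of $F$. The group $F_0^\times$ is stable under powers with exponents in ${}^*\mathbb Z$.

Polynomials, ranks of groups, transcendence degrees and multiplicative independence have their ordinary meaning. In particular, multiplicative independence refers to exponents in $\mathbb Z$. For a matrix $A$, we write $y^A$ for the tuple of monomials in $y$ given by the rows of $A$.

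For a subspace $W\subset k^n$ over a field $k$ of characteristic zero and a lattice $L\subset\mathbb Z^n$, put
$$e(W,L)=\dim W-\dim(W\cap kL).$$

We use two published theorems.

**Ax's theorem** [Ax, Theorem 3]. *Let $\mathcal M$ be a differential field of characteristic zero with field of constants $k$. Let $z_j\in\mathcal M$ and $y_j\in\mathcal M^\times$ satisfy $y_j'=y_jz_j'$ for $1\le j\le m$, where $m\ge1$. If the $z_j$ are $\mathbb Q$-linearly independent modulo $k$, then $\operatorname{trdeg}_k k(z,y)\ge m+1$.*

**The counting theorem** ([HP, Corollary 7.2], refining [PW]). *Let $(Z_\tau)$ be a family of subsets of $\mathbb R^a\times\mathbb R^b$ definable in $\mathbb R_{\mathrm{an},\exp}$, and let $\varepsilon>0$. There is $c$ with the following property, for all $\tau$ and $T\ge1$. Let $\Lambda\subset Z_\tau$ consist of points $(m,z)$ with $m$ rational of height at most $T$, and suppose that more than $cT^\varepsilon$ different $z$ occur. Then there is a continuous path $(m(t),z(t))$ in $Z_\tau$, for $0\le t\le1$, real analytic on $(0,1)$, such that $m(t)$ is semialgebraic, $z(t)$ is nonconstant, and $z(0)$ occurs in $\Lambda$.*

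**Lemma 3.1.** *Let $\mathcal M$ and $k$ be as in Ax's theorem. Let $z\in\mathcal M^n\setminus k^n$ and $y\in(\mathcal M^\times)^n$ satisfy $y_j'=y_jz_j'$. Let $W\subset k^n$ be a subspace such that $k(w\cdot z:w\in W)$ has transcendence degree at most $1$ over $k$. Then $L=\{l\in\mathbb Z^n:l\cdot z\in k\}$ is a proper saturated sublattice, and $\operatorname{trdeg}_kk(y)\ge e(W,L)$.*

*Proof.* The assertion about $L$ is clear. Ax's theorem gives
$$\operatorname{trdeg}_kk(z,y)\ge n-\operatorname{rk}L+1.$$
The hypothesis on $W$ gives $\operatorname{trdeg}_kk(z)\le1+n-\dim(W+kL)$. Subtract the second inequality from the first. ∎

**Lemma 3.2.** *Let $V\subset\mathbb G_m^n$ be a Zariski closed set over ${}^*\mathbb C$. Let $A$ be a matrix with $n$ columns and moderate entries, with row space $W\subset({}^*\mathbb C)^n$. Let $\Sigma\subset V({}^*\mathbb C)$ be an ultraproduct of finite sets $\Sigma_\nu$, where $\#\Sigma_\nu\ge N_\nu^\delta$ for a fixed $\delta>0$ and almost all $\nu$. Suppose $y^A$ is constant on $\Sigma$.*

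*Then there are $y\in\Sigma$ and a proper saturated sublattice $L\subset\mathbb Z^n$ such that*
$$V_{y,L}=\{Y\in V:\ Y^l=y^l\text{ for all }l\in L\}$$
*has dimension at least $e(W,L)$.*

*Proof.* Represent $V,A,W$ by $V_\nu,A_\nu,W_\nu$, where the equations of $V_\nu$ have supports in a fixed finite set. Statements about $\nu$ below hold for almost all $\nu$.

*Step 1: a path.* Let $\rho$ be the number of rows of $A$. Consider the sets
$$\{(m,z)\in\mathbb R^\rho\times\mathbb C^n:\ 0\le\operatorname{Im}z_j<2\pi,\ \ \exp z\in V_\nu,\ \ A_\nu z=b+2\pi i\,m\}.$$
They belong to a single definable family. Its parameters are $b\in\mathbb C^\rho$, the entries of $A_\nu$, and the coefficients of the equations of $V_\nu$.

Take logarithms in the indicated strip, and put $b=A_\nu\log y_0$ for some $y_0\in\Sigma_\nu$. Each $y\in\Sigma_\nu$ gives a point $(m,\log y)$ of this set, with $m\in\mathbb Z^\rho$ and $\|m\|\le n\|A_\nu\|$. Since $A$ is moderate, the counting theorem applies with a sufficiently small fixed $\varepsilon$. It yields a path $(m(t),z(t))$ with $y_\nu:=\exp z(0)\in\Sigma_\nu$.

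*Step 2: a holomorphic arc.* The semialgebraic path $m(t)$ need not have degree bounded in $\nu$, so we replace it before taking the ultraproduct.

The coordinates of $m(t)$ are algebraic over $\mathbb C(t)$. Hence Lemma 3.1 applies to $z(t)$, $\exp z(t)$ and $W_\nu$, in the fraction field of the ring of complex-valued real analytic functions on $(0,1)$. Let $L_\nu$ be the resulting lattice and put $e_\nu=e(W_\nu,L_\nu)$.

The Zariski closure $X_\nu\subset V_\nu$ of $\exp z((0,1))$ is irreducible and has dimension at least $\max(1,e_\nu)$. It contains $y_\nu$ by continuity, and the characters in $L_\nu$ are constant on it. So the analytic germ of $\exp^{-1}X_\nu$ at $z(0)$ has dimension at least $\max(1,e_\nu)$, and the linear forms in $\mathbb CL_\nu$ are constant on this germ.

Choose a basis $w_1,\dots,w_{e_\nu}$ of $W_\nu$ modulo $W_\nu\cap\mathbb CL_\nu$. Cut the germ by the equations $w_j\cdot(z-z(0))=0$ for $j<e_\nu$. The result has positive dimension, so it contains a nonconstant holomorphic arc $\hat z_\nu$ with $\hat z_\nu(0)=z(0)$. The forms in $W_\nu$ that are constant on this arc make up a subspace of codimension at most one.

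*Step 3: the ultraproduct.* The ultrapower of the field of meromorphic germs at $0$ is a differential field with constants ${}^*\mathbb C$. By Step 2, Lemma 3.1 applies in this field to $\hat z=[\hat z_\nu]$, $\hat y=[\exp\hat z_\nu]$ and $W$. Let $L$ be the resulting lattice, and put $y=[y_\nu]$.

For $l\in L$, the function $l\cdot\hat z_\nu$ is constant for almost all $\nu$, so $\hat y^{\,l}=y^l$. Thus $\hat y$ is a point of $V_{y,L}$ of transcendence degree at least $e(W,L)$ over ${}^*\mathbb C$. ∎

The next statement recasts the counting argument of [HP] as an inequality in the style of Zilber [Zi].

**Proposition 3.3.** *Let $y_1,\dots,y_n\in F^\times$ be multiplicatively independent modulo $F_0^\times$. Let $A$ be a matrix with moderate entries such that all coordinates of $y^A$ lie in $F_0$. Then*
$$\operatorname{trdeg}_{F_0}F_0(y)\ge\operatorname{rank}A,$$
*where the rank is taken over ${}^*\mathbb Q$.*

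*Proof.* We use induction on $n$, the case $n=0$ being trivial. Let $W$ be the row space of $A$, and let $V$ be the irreducible subvariety of $\mathbb G_m^n$ over $F_0$ with generic point $y$.

Choose finitely many equations for $V$ over $F_0$. Representatives of their coefficients and of the coordinates of $y^A$ generate number fields $K_\nu$. Along the ultrafilter, these fields have degree $N_\nu^{o(1)}$. Let $\Sigma_\nu$ be the orbit of the $\nu$-th representative of $y$ under $\operatorname{Gal}(\overline{\mathbb Q}/K_\nu)$. Since $y_1\notin F_0$, there is $\delta>0$ with $\#\Sigma_\nu\ge N_\nu^\delta$ for almost all $\nu$.

Lemma 3.2 gives a proper saturated lattice $L$ and a point $\sigma y$ with $\dim V_{\sigma y,L}\ge e(W,L)$. Here $\sigma=[\sigma_\nu]$ is an automorphism of $F$ fixing the chosen equations of $V$. Hence $\dim V_{y,L}\ge e(W,L)$ as well.

Let the rows of a matrix $P$ be a basis of $L$. Since $y$ is generic in $V$, the set $V_{y,L}$ is a generic fibre of $Y\mapsto Y^P$ on $V$. Therefore
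$$\operatorname{trdeg}_{F_0}F_0(y)-\operatorname{trdeg}_{F_0}F_0(y^P)\ge e(W,L).\tag{4}$$

The tuple $y^P$ has fewer than $n$ coordinates, and they are multiplicatively independent modulo $F_0^\times$. By Cramer's rule, the space of pairs of row vectors $(\lambda,\mu)$ with $\lambda A=\mu P$ has a basis with moderate entries. Each basis element satisfies $(y^P)^\mu=(y^A)^\lambda\in F_0$, and the corresponding vectors $\mu P$ span $W\cap{}^*\mathbb C L$. By induction,
$$\operatorname{trdeg}_{F_0}F_0(y^P)\ge\dim(W\cap{}^*\mathbb C L).$$
Adding this to (4) completes the proof. ∎

*Proof of Theorem 1.4.* Suppose there are counterexamples $(V_\nu,a_\nu)$ with $B=\nu$. Then $N_\nu:=\|a_\nu\|\to\infty$, and $a=[a_\nu]$ is orthogonal to no nonzero vector of $\mathbb Z^n$. Coprimality in bounded degree is a first-order property, so $V=[V_\nu]$ has dimension at most $n-2$.

Apply Lemma 3.2 to $\Sigma_\nu=\{x^{a_\nu}:x\in\mathbb C^\times\}\cap V_\nu^\circ$ and the matrix with rows $a_i\mathbf e_j-a_j\mathbf e_i$. Its row space is $W=a^\perp$. If $L=0$, we get $\dim V\ge n-1$, which is false.

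If $L\ne0$, then $L\not\subset W$, so $e(W,L)=n-\operatorname{rk}L>0$. Hence $V$ contains the whole irreducible coset $\{Y:Y^l=y^l\text{ for }l\in L\}$. By Łoś's theorem, the same holds for $V_\nu$ and $y_\nu$ for almost all $\nu$. This contradicts $y_\nu\in V_\nu^\circ$. ∎

## 4. Many common roots force small degree

Consider a sequence of reduced pairs whose sets $S_\nu$ of common roots satisfy $\#S_\nu\to\infty$. Let $N_\nu$ be the larger of the two degrees. Then $N_\nu\ge\#S_\nu$, so §3 applies. The ultraproduct $S\subset F^\times$ of the $S_\nu$ is uncountable, as is any nonprincipal ultraproduct over $\mathbb N$ of finite sets whose sizes tend to infinity.

**Proposition 4.1.** *There is an infinite subset of $S$ all of whose ratios lie in $F_0$.*

*Proof.* We now have $p,q,r,s\in{}^*\mathbb Z$ and $\alpha,\beta,\alpha',\beta'\in F^\times$. Let
$$M=\mathbb Zp+\mathbb Zq+\mathbb Zr+\mathbb Zs.$$
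This is a free abelian group of moderate elements, of some rank $n\le4$. If $n=1$, its generator divides all four gaps and so equals $\pm1$. The gaps would then be ordinary integers, contrary to $N_\nu\to\infty$. Thus $n\ge2$.

A basis of $M$ turns our trinomials into Laurent trinomials $\widetilde T_1,\widetilde T_2$ in $n$ variables over $F$. Their supports are $\{-p,0,q\}$ and $\{-r,0,s\}$ in $M\cong\mathbb Z^n$.

*These two polynomials are coprime.* A trinomial with non-collinear support is irreducible [BK, Lemma 4.2]. One with collinear support is, up to a monomial, a product of irreducible binomials in the direction of that support. So a common factor could occur in only two ways.

- Both supports are non-collinear and are translates of each other. Since $M$ is ordered, this gives $p=r$, which is excluded.
- Both supports are collinear, in the same direction. This gives $n=1$, which is also excluded.

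For an uncountable set $S'\subset S$, put
$$M(S')=\{m\in M:\ (x/x')^m\in F_0\text{ for all }x,x'\in S'\}.$$
This subgroup is saturated because $F_0$ is algebraically closed. Choose $S'$ so that $M_0=M(S')$ has maximal rank. After rescaling the variable, we may assume $1\in S'$. Put $E=F_0(\alpha,\beta,\alpha',\beta')$, so that $\operatorname{trdeg}_{F_0}E\le4$.

If $M_0=M$, we are done, because $1$ is a ${}^*\mathbb Z$-linear combination of $p,q,r,s$. Suppose instead that $M=M_0\oplus M_1$, where $M_1$ has basis $b_1,\dots,b_k$ with $k\ge1$.

Let $0\ne m\in M_1$. By maximality, each coset of $F_0^\times$ contains $x^m$ for only countably many $x\in S'$. Both $M_1$ and any finitely generated subgroup of $F^\times/F_0^\times$ are countable. We can therefore choose $x_1,\dots,x_5\in S'$ successively so that the $5k$ elements
$$y_{ij}=x_i^{b_j}$$
are multiplicatively independent modulo $F_0^\times$.

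*Case 1: $M_0=0$.* Then $k=n$. The relations $y_{ij}^{b_1}y_{i1}^{-b_j}=1$, for $2\le j\le n$, form a matrix of rank $5(n-1)$. By Proposition 3.3,
$$\operatorname{trdeg}_{F_0}F_0(y)\ge5(n-1).$$
But each tuple $(y_{i1},\dots,y_{in})$ is a zero of the coprime polynomials $\widetilde T_1,\widetilde T_2$, which are defined over $E$. So this transcendence degree is at most $4+5(n-2)$, a contradiction.

*Case 2: $M_0\ne0$.* Choose $0\ne m\in M_0$. Then $y_{ij}^m=(x_i^m)^{b_j}\in F_0$ for all $i,j$. By Proposition 3.3, all $5k$ elements $y_{ij}$ are algebraically independent over $F_0$. Since $5k>4+5(k-1)$, there is an index $i$ for which $y_{i1},\dots,y_{ik}$ are algebraically independent over $E$.

Each term of the equation $\alpha x_i^{-p}+\beta x_i^q-1=0$ is an element of $E^\times$ times a monomial in $y_{i1},\dots,y_{ik}$. The terms with the same monomial must sum to zero. A single term cannot vanish, so all three terms have the same monomial. Thus $p,q\in M_0$. In the same way $r,s\in M_0$, contradicting $k\ge1$. ∎

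## 5. The local obstruction

**Proposition 5.1.** *Suppose a reduced pair of trinomials of degrees at most $N$ has three common roots, and no ratio of two of these roots is a root of unity. Then these ratios have height $O(\log N)$.*

*Proof.* Fix an absolute value on $\overline{\mathbb Q}$. Put $\Theta=100N$ if it is archimedean and $\Theta=|pqrs|^{-1}$ otherwise. For positive reals, write $X\approx Y$ if $\Theta^{-c}\le X/Y\le\Theta^c$ for an absolute constant $c$. When $\Theta=1$, this means equality.

For $m\in\{p,q,r,s\}$, the binomial expansion gives
$$0<|\theta-1|<\Theta^{-1}\quad\Longrightarrow\quad|\theta^m-1|\approx|\theta-1|.\tag{5}$$
Indeed, the quotient $|\theta^m-1|/|\theta-1|$ equals $|m|$ in the non-archimedean case and lies in $[m/2,2m]$ in the archimedean case.

Label the roots so that $|z|\le|y|\le|x|$, and put $t=z/y$ and $\xi=y/x$. We claim that $|t|\approx1$. We may assume $|t|<\Theta^{-2}$.

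For the first trinomial,
$$\xi^q-1=\frac{v(y)-v(x)}{v(x)}=\frac{u(x)-u(y)}{v(x)}=\frac{u(y)}{v(x)}(\xi^p-1).$$
Apply (3) to the pairs $(z,y)$ and $(z,x)$, and repeat the computation for the second trinomial. This gives
$$|\xi^q-1|=\kappa\,|t|^p\,|\xi^p-1|,\qquad|\xi^s-1|=\kappa'\,|t|^r\,|\xi^r-1|.\tag{6}$$
Here $\kappa=\kappa'=1$ in the non-archimedean case, and $\kappa,\kappa'\in[1/2,2]$ otherwise. All the quantities in (6) are nonzero, because $\xi$ is not a root of unity. Since $|\xi|\le1$, both left sides are smaller than $\Theta^{-1}$.

Suppose $|\xi^p-1|<\Theta^{-1}$. Then (5) gives
$$|\xi^p-1|\approx|\xi^{pq}-1|\approx|\xi^q-1|.$$
By (6), $|t|^p\approx1$, and hence $|t|\approx1$. The same argument applies if $|\xi^r-1|<\Theta^{-1}$.

In the remaining case, $|\xi^p-1|\approx1\approx|\xi^r-1|$. Then (5) and (6) give
$$|t|^p\approx|\xi^q-1|\approx|\xi^{qs}-1|\approx|\xi^s-1|\approx|t|^r.$$
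Since $p\ne r$, we again obtain $|t|\approx1$. This proves the claim.

Inversion, together with $q\ne s$, gives $|y/x|\approx1$ in the same way. So every ratio $\theta$ of two of the roots satisfies $\log^+|\theta|\ll\log\Theta$ at every place. Summing over places with the usual weights yields
$$h(\theta)\ll\log(100N)+\log(pqrs)\ll\log N.\qquad∎$$

## 6. Roots of small height and small degree

Let $K$ be a number field of degree $d$ with a chosen absolute value. Let $\ell$ be its residue characteristic, and put $\ell=2$ in the archimedean case. For $\eta,c\in K^\times$ and an integer $s\ge3$ with $\eta^s\ne c$, consider the inequality
$$-\log|\eta^s/c-1|\le(2d\log\ell\,\log s)^{c_0}\,(1+h(\eta))(1+h(c)).\tag{7}$$
The theory of linear forms in logarithms gives (7), with an absolute constant $c_0$, in each of the following cases.

- The absolute value is archimedean (Matveev [Ma]).
- It is non-archimedean, $|\eta-1|<1$, $|c-1|<1$, and $\eta,c$ are multiplicatively independent (Bugeaud and Laurent [BL, Corollaire 1], with their parameter $g$ equal to $1$).

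We need to remove the independence assumption.

**Lemma 6.1.** *After enlarging $c_0$, inequality (7) holds in the non-archimedean case whenever $|\eta-1|<1$, $|c-1|<1$, and neither $\eta$ nor $\eta^s/c$ is a root of unity.*

*Proof.* We may assume that $\eta,c$ generate a group of rank one. Write $\eta=\zeta\theta^a$ and $c=\zeta'\theta^b$, with $\theta\in K^\times$, roots of unity $\zeta,\zeta'\in K$, and $a\ge1$. By (2), the integers $a,b$ are $O(d^2(h(\eta)+h(c)))$.

Let $w\le2d^2$ be the number of roots of unity in $K$, and put $m=w(as-b)$. Then $m\neq0$ and $(\eta^s/c)^{wa}=\eta^m$.

There is a positive integer $Q\le d(d+1)$ with $|\eta^Q-1|<\ell^{-1/(\ell-1)}$. To see this, note that $\operatorname{ord}_\ell(\eta-1)\ge1/d$. If $\ell>d+1$, take $Q=1$. Otherwise take the least power of $\ell$ exceeding $d$. Raising to the $\ell$-th power changes the order $\omega$ of the difference from $1$ to at least $\min(\ell\omega,\omega+1)$, so the final order exceeds $1$.

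The $\ell$-adic logarithm is an isometry on the disc $|X-1|<\ell^{-1/(\ell-1)}$. Therefore
$$|\eta^s/c-1|\ge|\eta^{mQ}-1|=|m|\,|\eta^Q-1|.$$
By (1), the left side of (7) is at most $h(m)+d(Qh(\eta)+\log2)$. This gives the required bound. ∎

**Proposition 6.2.** *There is no sequence of trinomials over $\overline{\mathbb Q}$, of degrees $N\to\infty$, each having eleven roots whose ten ratios to one of them*

- *are multiplicatively independent,*
- *have height at most $N^{o(1)}$, and*
- *generate a number field $K$ of degree $d\le N^{o(1)}$.*

*Proof.* Suppose there is such a sequence. By (2), a ratio $\theta$ of two different roots has $h(\theta)\ge N^{-o(1)}$. If $\theta$ is a unit, some archimedean absolute value satisfies $\log|\theta|\ge h(\theta)$. Otherwise some non-archimedean absolute value satisfies $\bigl|\log|\theta|\bigr|\ge(\log2)/d$. Fix such an absolute value and extend it to $\overline{\mathbb Q}$.

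Order the logarithms of the absolute values of the eleven roots. Some consecutive gap has size $\gamma\ge N^{-o(1)}$, and at least six roots lie on one side of it. After inversion if necessary, we obtain roots $z,x_0,\dots,x_5$ such that
$$t_i=z/x_i\quad\text{satisfies}\quad|t_i|\le e^{-\gamma}\qquad(0\le i\le5).$$
The five numbers $\xi_i=x_i/x_0$, for $1\le i\le5$, are multiplicatively independent.

Let $(r,s)$ be the gaps, so that $r+s=N$. By (3),
$$\xi_i^s=c_i\,\frac{1-t_0^N}{1-t_i^N},\qquad c_i=\frac{1-t_i^r}{1-t_0^r}.\tag{8}$$

We use the following pigeonhole observation. Any five elements $\zeta_i$ of an abelian group of order at most $N$ satisfy a relation
$$\prod\zeta_i^{e_i}=1,\qquad0\ne e\in\mathbb Z^5,\quad\|e\|\le N^{1/5}.\tag{9}$$
This holds because $(\lfloor N^{1/5}\rfloor+1)^5>N$.

After passing to a subsequence, we are in one of two cases.

*Case 1: $r\ge N^{1/4}$.* By (8), $|\xi_i^s-1|\le\exp(-N^{1/4-o(1)})$. Hence there are $s$-th roots of unity $\zeta_i$ with
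$$|\xi_i/\zeta_i-1|\le\exp(-N^{1/4-o(1)}).$$
In the archimedean case, this follows by taking the principal $s$-th root of $\xi_i^s$. In the non-archimedean case, take $\zeta_i$ nearest to $\xi_i$. Then $|\zeta_i-\zeta|\le|\xi_i-\zeta|$ for every other $s$-th root of unity $\zeta$, so $|s|\,|\xi_i-\zeta_i|\le|\xi_i^s-1|$. Moreover $|s|\ge1/N$.

Choose $e$ as in (9), and put $\eta=\prod\xi_i^{e_i}\in K$. Then $\eta\ne1$, and
$$|\eta-1|\le\exp(-N^{1/4-o(1)}),\qquad d\,h(\eta-1)\le N^{1/5+o(1)}.$$
This contradicts (1).

*Case 2: $r<N^{1/4}$.* For large $N$ we have $s\ge N/2$. Also $h(c_i)\le N^{1/4+o(1)}$.

In the archimedean case, put $\eta=\xi_1$ and $c=c_1$.

In the non-archimedean case, (8) shows that each $c_i$ reduces to $1$ and each $\xi_i$ reduces to an $s$-th root of unity. Apply (9) to the residues of the $\xi_i$, and put $\eta=\prod\xi_i^{e_i}$ and $c=\prod c_i^{e_i}$. Then $|\eta-1|<1$ and $|c-1|<1$. Since $|t_0|<1$, we also have $\log\ell\le d\,h(t_0)\le N^{o(1)}$.

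In both cases $\eta$ is not a root of unity, and
$$h(\eta)\le N^{1/5+o(1)},\qquad h(c)\le N^{9/20+o(1)}.$$
By (2), $h(\eta^s)\ge N^{1-o(1)}$, which exceeds $h(c)$ for large $N$. So $\eta^s/c$ is not a root of unity, and (7) applies. It gives
$$-\log|\eta^s/c-1|\le N^{13/20+o(1)}.$$
On the other hand, (8) and $|t_i^N|\le e^{-\gamma N}$ give
$$-\log|\eta^s/c-1|\ge N^{1-o(1)}.$$
This is a contradiction. ∎

## 7. Proof of Theorem 1.1 and its corollaries

We use the theorem of Beukers and Schlickewei [BS]: *the equation $u+v=1$ has at most $2^{8\rho+8}$ solutions in a finitely generated subgroup of $(\mathbb C^\times)^2$ of rank $\rho$.*

*Proof of Theorem 1.1.* Suppose the theorem is false. By Lemma 2.2, there is a sequence of reduced pairs whose numbers of common roots tend to infinity. Let $N$ be the larger degree of each pair.

Choose $2^{90}+1$ elements of the set given by Proposition 4.1. Taking representatives and passing to a subsequence, we obtain for each pair a set $R$ of $2^{90}+1$ common roots whose ratios generate a field of degree $N^{o(1)}$.

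These ratios generate a group of rank at least $10$. Otherwise the points $(u(x),v(x))$, for $x\in R$, would lie in a group of rank at most $10$, so there would be at most $2^{88}$ of them. Each such point determines $|x|$, so it arises from at most four common roots by Lemma 2.1. This would give $\#R\le2^{90}$.

We can therefore choose eleven roots in $R$ whose ten ratios to one of them are multiplicatively independent. By Proposition 5.1, these ratios have height $O(\log N)$. This contradicts Proposition 6.2, applied to the trinomial of degree $N$ in each pair. ∎

*Proof of Corollary 1.2.* The coefficients generate a field that embeds in $\mathbb C$, and greatest common divisors are unchanged by field extension. So we may take $K=\mathbb C$. If the trinomials are associate, their greatest common divisor has three terms.

Otherwise, let $e$ be the greatest common divisor of the four gaps. Write the trinomials as $x^if_1(x^e)$ and $x^jg_1(x^e)$, with $f_1(0)g_1(0)\ne0$. Their greatest common divisor is $x^{\min(i,j)}G(x^e)$, where $G=\gcd(f_1,g_1)$.

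By Theorem 1.1, $G$ has at most $C$ distinct roots. A nonzero root of a trinomial has multiplicity at most two, by the Vandermonde determinant. So $\deg G\le2C$, and $G$ has at most $2C+1$ terms. ∎

*Proof of Corollary 1.3.* (1) Let $f$ have exponents $a_0<a_1<a_2<a_3$. Its multiple roots are common roots of $xf'-a_3f$ and $xf'-a_2f$. These are trinomials with supports $\{a_0,a_1,a_2\}$ and $\{a_0,a_1,a_3\}$. They have different degrees, and their gaps have greatest common divisor $1$. Theorem 1.1 applies.

(2) We may assume that the line meets the torus. The coordinates then restrict to nonzero linear forms on it. If these fall into only two proportionality classes, the line is the closure of a coset. So assume there are at least three classes.

Any three pairwise non-proportional coordinates satisfy a linear relation with nonzero coefficients. This gives a trinomial equation for $x$, and the corresponding pair $(u(x),v(x))$ determines the point on the line.

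If two coordinates are proportional, then $|x|$ is fixed, and there are at most two such pairs. Otherwise we obtain trinomials with supports $\{a_0,a_1,a_2\}$ and $\{a_0,a_1,a_3\}$. Let $e$ be the greatest common divisor of their gaps. Theorem 1.1 leaves at most $C$ values of $x^e$, and each determines the point. ∎

## References

[AAS] F. Amoroso, N. H. Andriamandratomanana, D. Simon, *Sur une conjecture de Schinzel*, arXiv:2502.10549.

[ASZ] F. Amoroso, M. Sombra, U. Zannier, *Unlikely intersections and multiple roots of sparse polynomials*, Math. Z. 285 (2017).

[Ax] J. Ax, *On Schanuel's conjectures*, Ann. of Math. 93 (1971).

[BK] T. Bogart, E. Katz, *Obstructions to lifting tropical curves in surfaces in 3-space*, arXiv:1101.0297.

[BL] Y. Bugeaud, M. Laurent, *Minoration effective de la distance p-adique entre puissances de nombres algébriques*, J. Number Theory 61 (1996).

[BMZ] E. Bombieri, D. Masser, U. Zannier, *Anomalous subvarieties—structure theorems and applications*, Int. Math. Res. Not. (2007).

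[BS] F. Beukers, H. P. Schlickewei, *The equation x+y=1 in finitely generated groups*, Acta Arith. 78 (1996).

[CHM] L. Caporaso, J. Harris, B. Mazur, *Uniformity of rational points*, J. Amer. Math. Soc. 10 (1997).

[Do] E. Dobrowolski, *On a question of Lehmer and the number of irreducible factors of a polynomial*, Acta Arith. 34 (1979).

[FGS] M. Filaseta, A. Granville, A. Schinzel, *Irreducibility and greatest common divisor algorithms for sparse polynomials*, in *Number Theory and Polynomials*, Cambridge Univ. Press, 2008.

[HP] P. Habegger, J. Pila, *O-minimality and certain atypical intersections*, Ann. Sci. Éc. Norm. Supér. 49 (2016); arXiv:1409.0771.

[Ma] E. M. Matveev, *An explicit lower bound for a homogeneous rational linear form in logarithms of algebraic numbers, II*, Izv. Math. 64 (2000).

[PW] J. Pila, A. J. Wilkie, *The rational points of a definable set*, Duke Math. J. 133 (2006).

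[PZ] J. Pila, U. Zannier, *Rational points in periodic analytic sets and the Manin–Mumford conjecture*, Rend. Lincei Mat. Appl. 19 (2008).

[S1] A. Schinzel, *On the greatest common divisor of two univariate polynomials, I*, in *A Panorama of Number Theory or the View from Baker's Garden*, Cambridge Univ. Press, 2002.

[S2] A. Schinzel, *On the greatest common divisor of two univariate polynomials, II*, Acta Arith. 98 (2001), 95–106; corrigendum, Acta Arith. 115 (2004), 403.

[S3] A. Schinzel, *Polynomials with Special Regard to Reducibility*, with an appendix by U. Zannier, Cambridge Univ. Press, 2000.

[SV] H. P. Schlickewei, C. Viola, *Polynomials that divide many trinomials*, Acta Arith. 78 (1997), 267–273.

[Zi] B. Zilber, *Exponential sums equations and the Schanuel conjecture*, J. London Math. Soc. 65 (2002).
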